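\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\title{On the top homology group of the Torelli group in arbitrary genus}
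\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Torelli group $\I_g$ of a closed oriented surface of genus $g\ge 2$ has cohomological dimension $3g-5$. Its top homology group is known to be infinitely generated, but has been computed only for $g=2$ (Mess) and $g=3$ (Spiridonov). In this paper we compute it for every $g$. Namely, we prove that $H_{3g-5}(\I_g;\Z)$ is a direct sum of copies of the top homology group of the pure braid group on $g$ strands, one copy for each orthogonal splitting of the homology of the surface into $g$ summands of rank $2$. We give an explicit basis, which shows that one class generates the whole group as an $\Sp(2g,\Z)$-module. The main step is a vanishing theorem for the Torelli space of curves of compact type, which is proved by means of a spectral sequence for the complex of cycles.
\end{abstract}

\maketitle

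\section{Introduction}

Consider a closed oriented surface $S_g$ of genus $g\ge2$ and put $H=H_1(S_g;\Z)$. The mapping class group acts on $H$ through a surjection $\Mod(S_g)\to\Sp(2g,\Z)$, whose kernel $\I_g$ is the \textit{Torelli group}. By a \textit{splitting} we mean an unordered decomposition $H=V_1\oplus\cdots\oplus V_g$ into subgroups of rank $2$ that are pairwise orthogonal for the intersection form.

Bestvina, Bux, and Margalit \cite{BBM} proved that $\I_g$ has cohomological dimension $3g-5$ and that $H_{3g-5}(\I_g;\Z)$ is not finitely generated. The problem of computing this group has been solved in two cases. Mess \cite{Mes92} showed that $\I_2$ is free, with one generator for each splitting. Spiridonov \cite{Spi} showed that $H_4(\I_3;\Z)$ is a direct sum of free abelian groups of rank $2$, one for each splitting. For $g\ge4$, as far as we know, it has been unknown even whether $H_{3g-5}(\I_g;\Z)$ is finitely generated as an $\Sp(2g,\Z)$-module. The aim of this paper is to compute this module for all $g$.

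The generators come from a construction of Mess \cite{Mes90}, see also \cite{BBM}. Given an ordered splitting $(V_1,\ldots,V_g)$, choose subsurfaces $\Sigma_1\subset\cdots\subset\Sigma_{g-1}\subset S_g$ with connected boundaries such that $H_1(\Sigma_h;\Z)=V_1\oplus\cdots\oplus V_h$. For $h<g$, let $S_h$ be $\Sigma_h$ with a disk attached. Let $G_2\subset\I_2$ be generated by the twist about $\partial\Sigma_1$. Let $G_{h+1}\subset\I_{h+1}$ consist of the mapping classes supported in $\Sigma_h$ that turn into elements of $G_h$ when the disk is attached. Then $G_{h+1}$ is an extension of $G_h$ by the fundamental group of the unit tangent bundle of $S_h$. So $G_g$ is the fundamental group of a closed orientable aspherical manifold of dimension $3g-5$. This manifold gives the \textit{Mess class}
$$
\mu(V_1,\ldots,V_g)\in H_{3g-5}(\I_g;\Z),
$$
which is defined up to sign.

Denote by $PB_g$ the pure braid group on $g$ strands. Its top homology group $H_{g-1}(PB_g;\Z)$ is free abelian of rank $(g-1)!$, and the symmetric group $\mathfrak S_g$ acts on it by renumbering the strands.

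\begin{theorem}\label{thm_main}
Suppose that $g\ge2$. Then there is an isomorphism of\/ $\Sp(2g,\Z)$-modules
$$
H_{3g-5}(\I_g;\Z)\cong\Ind_{\SL(2,\Z)^g\rtimes\mathfrak S_g}^{\Sp(2g,\Z)}H_{g-1}(PB_g;\Z),
$$
where $\SL(2,\Z)^g$ acts trivially on $H_{g-1}(PB_g;\Z)$. Moreover, mark one summand in each splitting. Then the Mess classes $\mu(V_1,\ldots,V_g)$ with $V_1$ marked form a basis of $H_{3g-5}(\I_g;\Z)$.
\end{theorem}

\begin{cor}\label{cor_main}
For $g\ge2$, the $\Sp(2g,\Z)$-module $H_{3g-5}(\I_g;\Z)$ is generated by any one Mess class, and the group $H_{3g-6}(\I_g;\Z)$ is torsion-free.
\end{cor}

The \textit{Torelli space} $T_g$ of smooth complex curves $C$ with a symplectic isomorphism $H_1(C;\Z)\cong H$ is a $K(\I_g,1)$. Allowing stable curves all of whose nodes are separating, one obtains a larger complex manifold $T_g^c$, the \textit{Torelli space of curves of compact type}, see \cite{Hai06}. Most of our work goes into the following result.

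\begin{theorem}\label{thm_ct}
Suppose that $g\ge2$ and $k\ge3g-5$. Then $H_k(T_g^c)=0$ with coefficients in $\Z$ or in any field.
\end{theorem}

The idea of its proof is taken from Gaifullin's paper \cite{Gai20} on the spectral sequence for the action of $\I_3$ on the complex of cycles. There the condition $d^1y=0$ is converted into linear equations indexed by the codimension $1$ faces of cells. These equations are then shown to have no nonzero solution with finite support, by looking at an extremal element of the support, see \cite[Section~11]{Gai20}. We apply this method to the top diagonal of a similar spectral sequence, which converges to the homology of $T^c_g$ instead of $T_g$. The gain is that, for $T_g^c$, only certain pants decompositions contribute to this diagonal, so the equations can be solved in every genus.

Let us mention the other results on which this work builds, and some related ones. The complex of cycles was introduced in \cite{BBM}, and Section~\ref{sec_planar} refines the estimate for the dimensions of stabilizers proved there. The same complex is the main tool in \cite{Spi}. Curves of compact type were used to study Torelli groups by Mess \cite{Mes92} in genus $2$ and by Hain \cite{Hai02} in genus $3$. Below the top degree, Gaifullin proved that $H_k(\I_g;\Z)$ is infinitely generated for $2g-3\le k\le3g-6$ \cite{Gai18}, and is finitely generated for $k\le g-2$ \cite{Gai26a} and for $(g,k)=(3,2)$ \cite{Gai26b}. We do not address finite generation in the remaining degrees.

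\section{Scheme of the proof of Theorem~\ref{thm_main}}

We write $S=S_g$ and $\I=\I_g$. The proof has three steps.

First, to each multicurve $M$ without separating components we assign a complex manifold $X_M$. It is obtained from the quotient of Teichm\"uller space by the stabilizer of $M$ in $\I$ by allowing separating curves disjoint from $M$ to be pinched. In particular, $X_\varnothing=T_g^c$. Let $d(M)+1$ be the number of components of $S\setminus M$. We prove that $H_q(X_M)=0$ for $q+d(M)\ge3g-5$, unless $M$ is a pants decomposition of a special kind. If all components of $S\setminus M$ have genus $0$, this is a dimension count. Otherwise we use the complex of cycles of a component of positive genus, and show that $d^1$ is injective on the summands given by special pants decompositions.

Second, we consider the spectral sequence of the normal crossing divisor $T_g^c\setminus T_g$. By the first step, only the strata that parametrize trees of $g$ elliptic curves contribute to $H_{3g-5}(T_g)$. So a top homology class is determined by its coefficients at such trees. These coefficients satisfy the Arnold relations, which explains the appearance of the pure braid group.

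Third, we compute the coefficients of the Mess classes and find that they span all solutions of the Arnold relations.

Section~\ref{sec_prelim} contains the definitions and the construction of the spectral sequence for the complex of cycles. The first step takes Sections~\ref{sec_planar} and~\ref{sec_ct}. The other two steps are made in Sections~\ref{sec_coeff} and~\ref{sec_final}.

\section{Preliminaries}\label{sec_prelim}

Throughout, $\kk$ denotes a field. If a space has no homology above degree $k$ with coefficients in any field, then the same holds over $\Z$. Indeed, by the universal coefficient theorem its integral homology groups above degree $k$ are both torsion and torsion-free.

\subsection{Stabilizers of multicurves}
A \textit{multicurve} is a finite, possibly empty, family of pairwise disjoint and non-isotopic essential simple closed curves, considered up to isotopy. The letters $K$, $M$, $N$ stand for multicurves without separating components, and $\Delta$ for a multicurve all of whose components are separating. The components of $S\setminus M$ are called the \textit{pieces} of $M$ and are regarded as punctured surfaces. Unoriented curves are \textit{homologous} if their classes agree up to sign. Let $b(M)$ be the number of components of $M$ minus the number of classes of homologous components. We denote by $\I_M$ the stabilizer of $M$ in $\I$.

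\begin{fact}[{\cite[Corollary~1.8]{Iva}, \cite[Section~6.2]{BBM}}]\label{fact_stab}
The group $\I_M$ preserves every component of $M$ with its orientation. The kernel $BP(M)$ of the natural homomorphism $\eta\colon\I_M\to\PMod(S\setminus M)$ is generated by the elements $T_\gamma T_{\gamma'}^{-1}$, where $\gamma$ and $\gamma'$ are homologous components of $M$. It is central and free abelian of rank $b(M)$.
\end{fact}

The essential curves in a four-punctured sphere $R$ are of three \textit{types}, according to how they divide the punctures into pairs. The group $\PMod(R)$ is transitive on each type and is freely generated by the twists about any two curves that meet twice.

\subsection{Complex of cycles}
We need the complex of cycles for punctured surfaces. Let $Q$ be a connected surface of negative Euler characteristic, obtained from a closed surface $\overline Q$ by removing finitely many points, and let $y\in H_1(\overline Q;\Z)$. A \textit{cycle} for $y$ is an oriented multicurve $N$ in $Q$ with positive real weights $n_\gamma$ such that $\sum n_\gamma[\gamma]=y$ and no nonempty subfamily of $N$ has zero sum in $H_1(\overline Q;\Z)$.

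If $n^0_\gamma$ are the weights of a cycle, then all real weights on $N$ that give the class $y$ are of the form
\begin{equation}\label{eq_weights}
n_\gamma=n^0_\gamma+u(\gamma^+)-u(\gamma^-).
\end{equation}
Here $u$ is a function on the set of components of $Q\setminus N$, and $\gamma^\pm$ are the components on the two sides of $\gamma$. If $u$ is not constant, the differences $u(\gamma^+)-u(\gamma^-)$ cannot all be nonnegative, since the boundary of the region where $u$ is maximal would be a subfamily with zero sum. Hence the inequalities $n_\gamma\ge0$ define a bounded polytope $P_N$, whose dimension is one less than the number of components of $Q\setminus N$. These polytopes are the cells of the \textit{complex of cycles} $\B_y(Q)$. The same argument shows that $\B_0(Q)$ is a point, the empty cycle.

\begin{propos}\label{prop_acyclic}
The complex $\B_y(Q)$ is acyclic.
\end{propos}

\begin{proof}
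We may assume that $y\ne0$. For closed $Q$, the complex is contractible by \cite[Theorem~E]{BBM}. For a once-punctured torus, it is a point. So it suffices to show that adding a puncture does not change the homology.

Let $Q'=Q\setminus\{p\}$. Forgetting $p$ and adding up the weights of curves that become isotopic, we get a cellular map $\B_y(Q')\to\B_y(Q)$. A cell over $P_N$ is obtained either by placing $p$ in the complement of $N$ or by placing it between two equally oriented copies of a component of $N$. Up to isotopy in $Q'$, these choices correspond, respectively, to the vertices and the edges of the tree dual to the preimage of $N$ in the universal cover of $Q$, cf.~\cite{KLS}. Filter the cellular chains of $\B_y(Q')$ by the dimension of the image. The associated graded complex is the direct sum of the chain complexes of these trees, shifted by $\dim P_N$. Hence our map is a homology isomorphism.
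\end{proof}

\subsection{Curves of compact type}
The augmented Teichm\"uller space of $S$ is the union of strata $\CT_\Lambda$, where $\CT_\Lambda$ consists of the marked stable curves in which the multicurve $\Lambda$ is pinched. Let $\Z^\Lambda$ be the group generated by the twists about the components of $\Lambda$.

\begin{fact}[{\cite[Chapter~XV]{ACG}, \cite{HK}}]\label{fact_aug}
The stabilizer of a point $C\in\CT_\Lambda$ in $\Mod(S)$ is an extension of\/ $\operatorname{Aut}(C)$ by $\Z^\Lambda$. The point $C$ has a neighborhood $U$ that is invariant under the stabilizer and disjoint from all its other translates, such that $U/\Z^\Lambda$ is the smooth base of a universal deformation of $C$. The loci where the nodes persist are coordinate hyperplanes in it.
\end{fact}

An automorphism of a stable curve of compact type that acts trivially on homology fixes the leaves of the dual tree. So it fixes all components and nodes, and hence is trivial. Therefore the stabilizer in $\I$ of a point of $\CT_\Delta$ is $\Z^\Delta$. Put
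$$
\CT^M=\bigcup_{\Delta\text{ disjoint from }M}\CT_\Delta,\qquad X_M=\CT^M/\I_M.
$$
By Fact~\ref{fact_aug}, $X_M$ is a complex manifold of dimension $3g-3$, and the natural map $X_K\to X_M$ is a local homeomorphism whenever $M\subset K$. We have $X_\varnothing=T_g^c$. If no separating curve is disjoint from $M$, then $X_M$ is a $K(\I_M,1)$.

We also use the manifolds $T^c_{h,n}$ of $n$-pointed stable genus $h$ curves of compact type with a symplectic basis in homology. The forgetful map $T^c_{h,n+1}\to T^c_{h,n}$ is the universal curve. We have $T^c_{0,n}=\Mbar_{0,n}$, and $T^c_{1,n}$ is a bundle over the upper half-plane $\hh$ whose fiber is a compact connected complex manifold of dimension $n-1$. The space $T_2^c$ is the Siegel upper half-space and so is contractible, see \cite{Mes92,Hai06}.

Singular curves form a normal crossing divisor in $T^c_{h,n}$. Two nodes of one curve never divide the homology and the marked points in the same way. Hence each component of this divisor is smooth and has the form $T^c_{a,n_1}\times T^c_{h-a,n_2}$, where $n_1+n_2=n+2$.

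\subsection{Spectral sequence}
Let $Q$ be a piece of $M$ of positive genus, and let $y\in H_1(\overline Q;\Z)$ be primitive. The group $H_1(\overline Q;\Z)$ is the quotient of $H_1(Q;\Z)$ by the kernel of the intersection form, so $\I_M$ acts trivially on it. Hence $\I_M$ acts on $\B_y(Q)$. The stabilizer of $P_N$ is $\I_{M\cup N}$, and it fixes $P_N$ pointwise. Note that
\begin{equation}\label{eq_d}
d(M\cup N)=d(M)+\dim P_N.
\end{equation}

\begin{propos}\label{prop_ss}
There is a spectral sequence
\begin{equation}\label{eq_ss}
E^1_{p,q}=\bigoplus_NH_q(X_{M\cup N};\kk)\quad\Longrightarrow\quad H_{p+q}(X_M;\kk),
\end{equation}
where $P_N$ runs over representatives of the $\I_M$-orbits of $p$-cells of $\B_y(Q)$. The differential $d^1$ is the sum, with incidence signs, of the homomorphisms induced by the maps $X_{M\cup N}\to X_{M\cup N'}$ for the facets $P_{N'}$ of $P_N$.
\end{propos}

\begin{proof}
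Let $\pi_N\colon X_{M\cup N}\to X_M$ be the natural local homeomorphism. The sheaves $\mathcal C_p=\bigoplus_N(\pi_N)_!\kk$, with the signed facet maps, form a complex augmented over the constant sheaf $\kk$. Take a point $C\in\CT_\Delta\subset\CT^M$. The stalk of $\mathcal C_*$ at the image of $C$ has a basis indexed by the $\Z^\Delta$-orbits of cells $P_N$ with $N$ disjoint from $\Delta$. The group $\Z^\Delta$ fixes these cells. So the stalk is the chain complex of the subcomplex $\B^\Delta$ that they form.

Every component of $\Delta$ lying in $Q$ separates $Q$. So, if $Q_i$ are the components of $Q\setminus\Delta$, then $H_1(\overline Q)=\bigoplus H_1(\overline Q_i)$. Writing $y=\sum y_i$, we get $\B^\Delta=\prod\B_{y_i}(Q_i)$, which is acyclic by Proposition~\ref{prop_acyclic}. Thus $\mathcal C_*$ is a finite resolution of $\kk$. Now take the spectral sequence for its cohomology with compact supports, and apply Poincar\'e duality to $X_M$ and to every $X_{M\cup N}$.
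\end{proof}

\section{Multicurves with pieces of genus zero}\label{sec_planar}

We call $M$ \textit{special} if it is a pants decomposition and $b(M)=g-2$. Then $d(M)=2g-3$ and $\I_M=BP(M)$, so $X_M$ is homotopy equivalent to a torus of dimension $g-2$.

\begin{propos}\label{prop_planar}
Suppose that all pieces of $M$ have genus $0$ and $M$ is not special. Then $H_q(X_M;\kk)=0$ whenever $q+d(M)\ge3g-5$.
\end{propos}

In this section all pieces of $M$ have genus $0$. The dual graph $\Gamma$ of $M$ is connected, has no bridges, and has first Betti number $g$. Every vertex $v$ has valence $n_v\ge3$. Divide the half-edges at $v$ into parts according to the components of the space $\Gamma\setminus\{v\}$. This gives a partition $\CP_v$ of the punctures of the corresponding piece into $m_v$ parts, each with at least two elements. A curve in the piece separates $S$ if and only if it splits no part of $\CP_v$. We say that $v$ is a \textit{crossing} if $n_v=4$ and $m_v=2$, and put
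$$
\varepsilon_v=\begin{cases}-1&\text{if $v$ is a crossing,}\\ \max(m_v-3,0)&\text{otherwise.}\end{cases}
$$

\subsection{Homotopy dimension of $X_M$}
For a partition $\CP$ of $n\ge3$ marked points into $m$ parts, let $Z(\CP)\subset\Mbar_{0,n}$ be the open set of curves in which every part lies on a single irreducible component.

\begin{lem}\label{lem_Z}
The space $Z(\CP)$ has the homotopy type of a CW complex of dimension at most $n-3+\max(m-3,0)$.
\end{lem}

\begin{proof}
Put $r=\max(m,3)$ and choose $r$ marked points meeting all parts. We claim that the forgetful morphism $Z(\CP)\to\Mbar_{0,r}$ is affine. Add the other points one at a time, and let $Z'\to Z$ be one step of the resulting tower. Let $q$ be the new point and $p$ an old point in the same part. Then $Z'$ is the open subset of the universal curve over $Z$ where $q$ lies on the component containing $p$ and differs from the nodes and the old points. The only exception is that $q=p$ is allowed if $p$ is the only old point of its part.

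The line bundle $\mathcal O(p)$ maps the universal curve to a $\mathbb P^1$-bundle over $Z$, contracting the components that do not contain $p$. Every contracted branch contains an old point. So $Z'$ is identified with the complement of a nonempty union of sections of this bundle, and is affine over $Z$. The claim follows.

The projective variety $\Mbar_{0,r}$ is covered by $r-2$ affine open sets, and hence so is $Z(\CP)$. Their intersections are smooth affine varieties of dimension $n-3$, which have homotopy dimension at most $n-3$ by the Andreotti--Frankel theorem \cite{AF}. The space $Z(\CP)$ is the homotopy colimit of these intersections over a simplex of dimension $r-3$.
\end{proof}

\begin{lem}\label{lem_bundle}
The manifold $X_M$ is a bundle with fiber $K(BP(M),1)$ over a covering $\widetilde Z$ of $\prod_vZ(\CP_v)$. The space $\widetilde Z$ is the product of one copy of\/ $\C$ for each crossing and a covering of the product of the remaining factors. Consequently, $H_q(X_M;\kk)=0$ for
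\begin{equation}\label{eq_bound}
q+d(M)>2g-3+b(M)+\sum_v\varepsilon_v.
\end{equation}
\end{lem}

\begin{proof}
Cut a hyperbolic surface in $\CT^M$ along the geodesics of $M$ and attach a half-infinite cylinder to each boundary component. By a theorem of Mondello \cite[Section~5]{Mon}, attaching cylinders identifies the augmented Teichm\"uller space of a bordered surface, with positive boundary lengths, with the product of the augmented Teichm\"uller space of the punctured surface and the space of these lengths. This homeomorphism is equivariant and preserves strata. Taking the twist parameters into account, we see that $\CT^M$ is a bundle with fiber $\R_{>0}^M\times\R^M$ over $\prod_v\CT_v$. Here $\CT_v$ is the preimage of $Z(\CP_v)$ in the augmented Teichm\"uller space of the piece.

The group $BP(M)$ acts on the fibers by translations. Stable pointed rational curves have no automorphisms. So the stabilizer in $\PMod(S\setminus M)$ of a point of $\prod\CT_v$ is generated by the twists about the pinched curves. These twists belong to $\I_M$ and act trivially on the fiber over this point. Hence $\widetilde Z=\bigl(\prod\CT_v\bigr)/\eta(\I_M)$ is a covering of $\prod Z(\CP_v)$, and $X_M\to\widetilde Z$ is the required bundle.

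Let $v$ be a crossing, $\delta$ a separating curve in its piece, and $\gamma$ a curve in the piece that meets $\delta$ twice. Then $Z(\CP_v)\cong\C^*$, and its fundamental group is generated by $T_\gamma$. The curve $\delta$ gives a decomposition $H=H'\oplus H''$, and $[\gamma]$ has nonzero components in both summands. Suppose that an element of $\I_M$ projects to $T_\gamma^j\in\pi_1(\C^*)$. Modulo twists about separating curves, it is the product of $T_\gamma^j$ and a mapping class preserving both sides of $\delta$. Hence $T_\gamma^j$ preserves $H'$, which forces $j=0$. This proves the second assertion. The last one follows from Lemma~\ref{lem_Z} and the equality $\sum(n_v-3)=2g-3-d(M)$.
\end{proof}

\subsection{Blocks}
Two components of $M$ are homologous if and only if every circuit of $\Gamma$ through one of the corresponding edges passes through the other. Equivalently, the two edges together disconnect $\Gamma$. This defines homologous edges, and the number $b$, for any connected graph without bridges.

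Given two homologous edges, remove them, and in each of the two remaining components join their two endpoints by a new edge. We obtain connected graphs $\Gamma'$ and $\Gamma''$ without bridges. The valences and the partitions $\CP_v$ do not change. The classes of homologous edges of $\Gamma$ are those of $\Gamma'$ and $\Gamma''$, with the classes of the two new edges merged. So, denoting the first Betti number by $\beta$, we have
$$
b(\Gamma)=b(\Gamma')+b(\Gamma'')+1,\qquad\beta(\Gamma)=\beta(\Gamma')+\beta(\Gamma'')-1.
$$
Repeat this operation as long as possible, and call the resulting graphs $\Gamma_j$ \textit{blocks}. Then
\begin{equation}\label{eq_blocks}
g-2-b(M)=\sum_j\bigl(\beta(\Gamma_j)-2\bigr).
\end{equation}
All valences are at least $3$, so $\beta(\Gamma_j)\ge2$. Equality holds only for the theta graph and for the graph with one vertex and two loops, whose vertex is a crossing. Thus $M$ is special if and only if all blocks are theta graphs.

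\begin{proof}[Proof of Proposition~\ref{prop_planar}]
By \eqref{eq_blocks}, the right-hand side of \eqref{eq_bound} equals $3g-5-\sum_js_j$, where
$$
s_j=\beta(\Gamma_j)-2-\sum_{v\in\Gamma_j}\varepsilon_v.
$$
We have $s_j=0$ for a theta graph and $s_j=1$ for the other block with $\beta=2$. Suppose that $\beta(\Gamma_j)\ge3$. If $m_v\le2$ for all $v\in\Gamma_j$, then $s_j\ge1$. Otherwise $\sum\varepsilon_v\le\sum(m_v-1)-2$. Cutting $\Gamma_j$ at its cut points gives $1+\sum(m_v-1)$ graphs, each of which contains a circuit. So $\beta(\Gamma_j)\ge1+\sum(m_v-1)$, and again $s_j\ge1$. Since some block is not a theta graph, we get $\sum s_j\ge1$.
\end{proof}

\begin{lem}\label{lem_edge}
Suppose that $M$ is special and a component $\gamma$ of $M$ joins two pieces from different blocks. Then $\gamma$ is homologous to another component of $M$, and no other component joins the same two pieces.
\end{lem}

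\begin{proof}
Consider the step at which the two vertices get separated. All edges joining them are removed at this step, which proves the first assertion. If there were two such edges, this step would create a loop at a trivalent vertex, and hence a bridge.
\end{proof}

\section{Proof of Theorem~\ref{thm_ct}}\label{sec_ct}

Since $T_2^c$ is contractible, we assume that $g\ge3$. Theorem~\ref{thm_ct} is the case $M=\varnothing$ of the following proposition.

\begin{propos}\label{prop_vanish}
Suppose that $M$ is not special. Then $H_q(X_M;\kk)=0$ whenever $q+d(M)\ge3g-5$.
\end{propos}

The next lemma describes the components of $d^1$ that we need. For $g=3$, part~(b) corresponds to the computation in \cite[Section~7.2]{Gai20}.

\begin{lem}\label{lem_face}
Suppose that one piece $R$ of $K$ is a four-punctured sphere and the other pieces are three-punctured spheres.

\textnormal{(a)} Assume that $R$ contains a separating curve, and let $\gamma\subset R$ be non-separating. Then $b(K\cup\gamma)=b(K)$, the map $X_{K\cup\gamma}\to X_K$ is a homotopy equivalence, and the curves in $R$ homologous to $\gamma$ form one $\I_K$-orbit.

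\textnormal{(b)} Assume that $b(K)=g-3$. Let $\gamma$ run over representatives of the $\I_K$-orbits of curves in $R$ such that $K\cup\gamma$ is special. Then the images in $H_{g-2}(X_K;\kk)$ of generators of the spaces $H_{g-2}(X_{K\cup\gamma};\kk)\cong\kk$ are linearly independent.
\end{lem}

\begin{proof}
(a) A separating curve $\delta\subset R$ gives a decomposition $H=H'\oplus H''$. The class of every component of $K$ lies in one of the summands. The two non-separating types of curves in $R$ have classes $a'+a''$ and $a'-a''$, where $a'\in H'$ and $a''\in H''$ are nonzero. Hence $\I_{K\cup\gamma}=BP(K\cup\gamma)=BP(K)$. By Lemma~\ref{lem_bundle}, $X_K$ is a bundle over $\C$ with fiber $K(BP(K),1)$, so our map is a homotopy equivalence. The twists about separating curves generate a normal subgroup of $\PMod(R)$, and the quotient is generated by $T_\gamma$. So this subgroup is transitive on the curves of the same type as $\gamma$.

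(b) The multicurve $K\cup\gamma$ is special exactly when $\gamma$ is homologous to a component of $K$. We may assume that such curves exist. By (a), $R$ contains no separating curves. So $X_K$ is a $K(\I_K,1)$. By Fact~\ref{fact_stab}, $\I_K\cong\Z^{g-3}\times F$, where $F=\eta(\I_K)$ is a subgroup of the free group $\PMod(R)$. Thus $H_{g-2}(X_K;\kk)=H_1(F;\kk)$, and the classes in question are, up to nonzero factors, the classes of the twists $T_\gamma\in F$.

Let $c_1,\ldots,c_4\in H$ be the boundary classes of $R$. Since $R$ contains no separating curves, $c_1+\cdots+c_4=0$ is the only relation between them. The classes $c_1+c_2$, $c_2+c_3$, $c_1+c_3$ of the three types are therefore independent. Their span contains $2c_4$ but not $c_4$. On the other hand, independent classes of components of a multicurve always span a direct summand of $H$. Hence at least one of the three types does not occur among our curves $\gamma$.

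Now $F$ is the fundamental group of a covering $Y$ of $\mathcal M_{0,4}$. Different $F$-orbits of our curves correspond to different punctures of $Y$, and $T_\gamma$ is a loop around the corresponding puncture. Fill in these punctures to get a connected surface $Y^+$. It is not compact, because its image in $\Mbar_{0,4}$ is dense and omits a point. So $H_2(Y^+;\kk)=0$, and the boundary map $H_2(Y^+,Y;\kk)\to H_1(Y;\kk)$ is injective. This is the required independence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_vanish}]
We use induction on the sum of the genera of the pieces. The base is Proposition~\ref{prop_planar}. Suppose that $M$ has a piece $Q$ of positive genus, and consider spectral sequence~\eqref{eq_ss}. The induction hypothesis applies to every non-special multicurve $M\cup N$ in it. By \eqref{eq_d}, the only nonzero summands with $p+q+d(M)\ge3g-5$ are the spaces $H_{g-2}(X_{M\cup N};\kk)\cong\kk$ with $M\cup N$ special. They all lie in one term $E^1_{p,g-2}$. It remains to prove that $d^1$ is injective on this term.

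An element of the kernel is a system of coefficients $\lambda_N\in\kk$ supported on finitely many $\I_M$-orbits of cells. We show that all of them vanish.

\textsl{Case 1: $Q$ is not a twice-punctured torus.} The piece $Q$ is not a once-punctured torus, since $M$ has no separating components, and it is not a closed surface of genus $2$. So $\chi(Q)\le-3$. Suppose that $M\cup N$ is special. Then $N$ cuts $Q$ into at least three pieces, and these cannot all belong to one block.

Every facet of $P_N$ is given by an equation $n_\gamma=0$. The curves $\gamma$ that give facets connect all components of $Q\setminus N$. Indeed, otherwise we could add an arbitrary constant to the function $u$ in \eqref{eq_weights} on one connected group of components, and $P_N$ would be unbounded. So some facet is given by a curve $\gamma$ that joins different blocks. By Lemma~\ref{lem_edge}, no other curve joins the same two pieces, so no other weight vanishes identically on this facet. Thus the facet is $P_{N\setminus\gamma}$. By the same lemma, the multicurve $K=M\cup(N\setminus\gamma)$ satisfies $b(K)=g-3$.

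The cells that contribute to the component of $d^1\lambda$ in $H_{g-2}(X_K;\kk)$ are obtained from $N\setminus\gamma$ by adding an oriented curve $\gamma'$ such that $K\cup\gamma'$ is special. Such a curve is homologous to a component $\gamma''$ of $K$. Since $\gamma'$ has nonzero intersection number with some curve in $Q$, we have $\gamma''\in N\setminus\gamma$. The classes of $\gamma'$ and $\gamma''$ in $H_1(\overline Q)$ agree up to sign and may not be opposite, so the orientation of $\gamma'$ is determined. Thus this component of $d^1\lambda$ has at most one term for each $\I_K$-orbit of curves $\gamma'$. Lemma~\ref{lem_face}(b) gives $\lambda_N=0$.

\textsl{Case 2: $Q$ is a twice-punctured torus.} Let $c\ne0$ be the class in $H$ of a boundary curve of $Q$. An oriented curve in $Q$ that represents $y$ has class $a+jc$ in $H$, where $a$ is fixed; we call $j$ its \textit{height}. If $M\cup N$ is special, then $N$ consists of two such curves whose heights differ by $1$.

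Assume that $\lambda\ne0$. Heights are $\I_M$-invariant and the support of $\lambda$ is finite modulo $\I_M$. So we can choose $N=\gamma\cup\gamma'$ with $\lambda_N\ne0$ and with the height $j$ of $\gamma$ as large as possible. Put $K=M\cup\gamma$. The piece $Q\setminus\gamma$ contains a separating curve. Every edge in the support of $\lambda$ with endpoint $P_\gamma$ has its second curve at height $j-1$. By Lemma~\ref{lem_face}(a), these edges form one $\I_K$-orbit, and its contribution to $H_{g-2}(X_K;\kk)$ is nonzero. This contradicts $d^1\lambda=0$.
\end{proof}

\section{Coefficients of a top homology class}\label{sec_coeff}

\subsection{Homology of boundary strata}
Put $e(h,n)=3h-6+2n$ for $h\ne1$, and $e(1,n)=2n-2$.

\begin{propos}\label{prop_pointed}
We have $H_k(T^c_{h,n};\kk)=0$ for $k>e(h,n)$.
\end{propos}

\begin{proof}
For $h\le1$, the space is homotopy equivalent to a closed manifold of dimension $e(h,n)$. For $n=0$, this is Theorem~\ref{thm_ct}. We proceed by induction on the dimension. Suppose that $h\ge2$, and consider the universal curve $\pi\colon T^c_{h,n+1}\to T^c_{h,n}$. The sheaves $R^0\pi_*\kk$ and $R^1\pi_*\kk$ are constant. An element of a stalk of $R^2\pi_*\kk$ is a collection of degrees, one for each component of the curve. A collection of total degree $0$ is freely determined by the sums of the degrees on one side of each node. So there is an exact sequence
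$$
0\to\bigoplus_D\kk_D\to R^2\pi_*\kk\to\kk\to0,
$$
where $D$ runs over the locally finite family of components of the boundary divisor. By the induction hypothesis, $D=T^c_{a,n_1}\times T^c_{h-a,n_2}$ has no cohomology above degree
$$
e(a,n_1)+e(h-a,n_2)\le3h-12+2(n+2)+2=e(h,n).
$$
Hence no sheaf $R^q\pi_*\kk$ has cohomology above degree $e(h,n)$. The Leray spectral sequence gives the bound $e(h,n)+2=e(h,n+1)$.
\end{proof}

The closed strata of $T_g^c$ are indexed by trees $\tau$ equipped with an orthogonal decomposition $H=\bigoplus_vH_v$ over the vertices, where a vertex with $H_v=0$ has valence at least $3$. If $H_v$ has rank $2g_v$ and $v$ has valence $n_v$, then the stratum is
$$
D_\tau=\prod_vT^c_{g_v,n_v}.
$$
Its codimension is the number $|\tau|$ of edges. Let $w(\tau)$ be the number of vertices with $g_v\ne1$. The tree has $|\tau|+1$ vertices and $\sum n_v=2|\tau|$, so
\begin{equation}\label{eq_sum}
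\sum_ve(g_v,n_v)=3g-5-|\tau|-w(\tau).
\end{equation}
By Proposition~\ref{prop_pointed}, $D_\tau$ has no homology above this degree over any field, and hence over $\Z$.

We call $\tau$ \textit{elliptic} if $w(\tau)=0$. Thus an elliptic tree is a tree whose vertices are the summands of a splitting.

\subsection{Coefficients}
Let $A$ be $\Z$ or a field, and let $\CJ_g$ be the constant sheaf $A$ on $T_g$ extended by zero to $T_g^c$. As for any normal crossing divisor (cf.~\cite{Del}), it has a resolution whose $m$th term is $\bigoplus_{|\tau|=m}A_{D_\tau}\otimes o_\tau$. Here $o_\tau\cong\Z$ is the top exterior power of the free abelian group on the edges of $\tau$. We obtain a spectral sequence
\begin{equation}\label{eq_gysin}
\mathsf E_1^{m,q}=\bigoplus_{|\tau|=m}H^q_c(D_\tau;A)\otimes o_\tau\quad\Longrightarrow\quad H_c^{m+q}(T_g;A)=H_{6g-6-m-q}(\I;A).
\end{equation}
By \eqref{eq_sum} and Poincar\'e duality, the summand for $\tau$ vanishes if $m+q<3g-1+w(\tau)$. So all terms of total degree less than $3g-1$ vanish, and only elliptic trees contribute in total degree $3g-1$.

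If $g_v\le1$ for all $v$, then $D_\tau$ is a bundle over $\hh^g$ with compact connected fiber. Hence $H_c^{2g}(D_\tau;A)\cong A$ is generated by the pullback of the orientation class of $\hh^g$. Therefore \eqref{eq_gysin} yields an $\Sp(2g,\Z)$-equivariant injection
\begin{equation}\label{eq_c}
\mathbf c\colon H_{3g-5}(\I;A)\hookrightarrow\mathsf E_1^{g-1,2g}=\bigoplus_{t\text{ elliptic}}A\otimes o_t,
\end{equation}
whose image lies in the kernel of $d_1$. We call the components $\mathbf c_t$ of $\mathbf c$ the \textit{coefficients}.

\subsection{Arnold relations}
Fix a splitting $\CV$. Consider the exterior algebra on generators $\omega_{uv}=\omega_{vu}$, where $u$ and $v$ are distinct summands of $\CV$. For a tree $t$ on $\CV$, identify the dual of $o_t$ with the group generated by the product of the $\omega_{uv}$ over the edges of $t$. Then the $\CV$-part of \eqref{eq_c} consists of the $A$-valued linear functions on the span of these tree monomials.

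Let $\tau$ be a tree whose vertices are the summands of $\CV$ and one trivalent vertex of genus $0$, joined to $u$, $v$, $w$ by edges $f_u$, $f_v$, $f_w$. Exactly three elliptic trees are obtained from $\tau$ by contracting an edge, namely, by contracting one of these three edges. Restriction to $D_\tau$ preserves the generators of $H^{2g}_c$. The signs in $d_1$ are those in
$$
f_v\wedge f_w-f_u\wedge f_w+f_u\wedge f_v.
$$
So the $\tau$-component of $d_1$ is, up to sign, the evaluation at
\begin{equation}\label{eq_arnold}
(\omega_{uv}\omega_{vw}+\omega_{vw}\omega_{wu}+\omega_{wu}\omega_{uv})\,\omega',
\end{equation}
where $\omega'$ is the product over the other edges of $\tau$. Let $L_\CV$ be the quotient of the integral span of the tree monomials by all elements \eqref{eq_arnold}. We have proved that $\mathbf c$ is an injection
\begin{equation}\label{eq_inj}
H_{3g-5}(\I;A)\hookrightarrow\bigoplus_\CV\Hom(L_\CV,A).
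\end{equation}

\begin{lem}\label{lem_paths}
The group $L_\CV$ has a basis consisting of the monomials of the $(g-1)!$ paths that start at the marked summand. It is isomorphic to $H^{g-1}(PB_g;\Z)$ as an $\mathfrak S_g$-module.
\end{lem}

\begin{proof}
Take the marked summand as the root. If a vertex $v$ of a tree has two children $u$ and $w$, then \eqref{eq_arnold} expresses this tree through the two trees in which one of $u$ and $w$ has become a child of the other. In both of them the sum of the distances to the root is larger. So the paths generate $L_\CV$.

By Arnold's theorem \cite{Arn}, the ring $H^*(PB_g;\Z)$ is generated by classes $\omega_{uv}$ satisfying the three-term relations, and $H^{g-1}(PB_g;\Z)$ is a free abelian group of rank $(g-1)!$ spanned by tree monomials. So $L_\CV$ maps equivariantly onto this group. Since $L_\CV$ has $(g-1)!$ generators, both assertions follow.
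\end{proof}

\section{Proof of Theorem~\ref{thm_main}}\label{sec_final}

Fix an ordered splitting $(V_1,\ldots,V_g)$. A tree on $V_1,\ldots,V_h$ is \textit{increasing} if the indices increase along every path starting at $V_1$. Equivalently, $V_h$ is a leaf and its removal leaves an increasing tree.

\begin{propos}\label{prop_mess}
The coefficient of $\mu(V_1,\ldots,V_g)$ at an elliptic tree $t$ equals $\pm1$ if $t$ is an increasing tree on $V_1,\ldots,V_g$, and equals $0$ otherwise.
\end{propos}

To prove this, we express the coefficients locally. Take $A=\Z$. Choose a point $z_i\in\hh$ for each $V_i$, and regard $T_h^c$ as the space of curves with homology $V_1\oplus\cdots\oplus V_h$. For a tree $t$ on $V_1,\ldots,V_h$, let $Y_t$ be the fiber of $D_t\to\hh^h$ over $(z_1,\ldots,z_h)$. This is a compact connected complex manifold of dimension $h-2$. Put $Y_h=\bigcup_tY_t$.

Take a point of $Y_t$ with exactly $h-1$ nodes. It has a polydisk neighborhood $W_t\subset T_h^c$ with coordinates $(s,z,x)\in\C^{h-1}\times\C^h\times\C^{h-2}$, in which the boundary divisor is $\{s_1\cdots s_{h-1}=0\}$ and $Y_h$ is $\{s=0,\ z=0\}$. Below, $H^*_{Y_h}$ denotes cohomology with supports in $Y_h$.

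\begin{lem}\label{lem_local}
Suppose that $\xi\in H^{3h-1}_{Y_h}(T_h^c;\CJ_h)$, and let $\overline\xi$ be its image in $H^{3h-1}_c(T_h;\Z)=H_{3h-5}(\I_h;\Z)$. For a tree $t$ on $V_1,\ldots,V_h$, we have $H^{3h-1}_{Y_h}(W_t;\CJ_h)\cong\Z$, and the restriction of $\xi$ to $W_t$ equals $\pm\mathbf c_t(\overline\xi)$. All other coefficients of $\overline\xi$ vanish.
\end{lem}

\begin{proof}
Consider the analogues of \eqref{eq_gysin} for cohomology with supports in $Y_h$, on $T_h^c$ and on $W_t$. The first of them maps both to \eqref{eq_gysin} and to the second.

The summands of the first one are the groups $H_{6h-6-2m-q}(Y_h\cap D_\tau)$. Since $Y_h$ has real dimension $2h-4$, they vanish for $m<h-1$ and $m+q\le3h-1$. So $\xi$ has a well-defined leading term in $\mathsf E_1^{h-1,2h}$, and this term maps to $\mathbf c(\overline\xi)$. For an elliptic tree on another splitting, the stratum does not meet $Y_h$, so the coefficient is $0$.

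In the second spectral sequence, the summands are nonzero only for $q=2(2h-1-m)$ and $m\le h-1$. So its only term of total degree at most $3h-1$ is $H^{2h}_{Y_t}(D_t\cap W_t)\cong\Z$. This term survives, because there is nothing in the columns $m>h-1$. Finally, the maps
$$
H_c^{2h}(D_t)\longleftarrow H^{2h}_{Y_t}(D_t)\longrightarrow H^{2h}_{Y_t}(D_t\cap W_t)
$$
are isomorphisms, since all three groups are generated by the Thom class of $Y_t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_mess}]
We construct classes $\xi_h\in H^{3h-1}_{Y_h}(T_h^c;\CJ_h)$ inductively. Let $D=T^c_{h,1}\times\hh\subset T^c_{h+1}$ be the divisor on which $V_{h+1}$ splits off. Let $D^\circ\subset D$ be the set of curves with only one node. Consider the sequence of constant sheaves extended by zero
\begin{equation}\label{eq_tube}
0\to\CJ_{h+1}\to\Z_{T_{h+1}\cup D^\circ}\to\Z_{D^\circ}\to0.
\end{equation}
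For $h=1$ we have $D=D^\circ=\hh^2$, and we let $\xi_2$ be the image of the class of the point $(z_1,z_2)$ under the connecting homomorphism of \eqref{eq_tube}. For $h\ge2$ we obtain $\xi_{h+1}$ from $\xi_h$ by three operations:
\begin{itemize}
\item pull back along the universal curve $\pi\colon T^c_{h,1}\to T_h^c$,
\item multiply by the class of the point $z_{h+1}$ in $H^2_{z_{h+1}}(\hh;\Z)$,
\item apply the connecting homomorphism of \eqref{eq_tube}.
\end{itemize}
This makes sense because $D^\circ=\pi^{-1}(T_h)\times\hh$. The result is supported in $\pi^{-1}(Y_h)\times\{z_{h+1}\}$, which lies in $Y_{h+1}\cap D$.

The class $\overline\xi_2$ is a small loop around $D$, that is, the twist generating $G_2$. Under Poincar\'e duality, the three operations replace a family of smooth curves by its total space, place this total space in $D^\circ$, and pass to the circle bundle normal to $D^\circ$. This circle bundle is the bundle of unit tangent vectors to the curves of the family. So the operations reproduce the passage from $G_h$ to $G_{h+1}$, and $\overline\xi_g=\pm\mu(V_1,\ldots,V_g)$.

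Clearly, $\xi_2$ restricts to a generator on $W_t$ for the only tree $t$ on $V_1,V_2$. Let $t'$ be a tree on $V_1,\ldots,V_{h+1}$. If $V_{h+1}$ is not a leaf, then $W_{t'}$ does not meet $D$, so $\xi_{h+1}$ restricts to zero on it. Otherwise, let $t$ be obtained by removing this leaf. We may take for $W_{t'}$ the product of $W_t$ with three disks, which parametrize the position of the new node, the period of the new elliptic curve, and the smoothing of the new node. On $W_{t'}$, the three operations are the cross products with generators of degrees $0$, $2$, and $1$ on these disks. So they take a generator of the local group to a generator. By Lemma~\ref{lem_local}, $\mathbf c_{t'}(\overline\xi_{h+1})=\pm\mathbf c_t(\overline\xi_h)$, and the proposition follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main} and Corollary~\ref{cor_main}]
Suppose that $V_1$ is marked. Among the paths starting at $V_1$, the only increasing one is $V_1,V_2,\ldots,V_g$. By Proposition~\ref{prop_mess}, injection \eqref{eq_inj} takes the Mess classes with marked first summand, up to sign, to the basis dual to the path bases of Lemma~\ref{lem_paths}. Hence \eqref{eq_inj} is an isomorphism and these classes form a basis, both over $\Z$ and over any field.

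The group $\Sp(2g,\Z)$ is transitive on splittings, with stabilizer $\SL(2,\Z)^g\rtimes\mathfrak S_g$. It acts on $T_g^c$ holomorphically and so respects the generators of the groups $H_c^{2g}(D_t;\Z)$. Thus the stabilizer of $\CV$ acts on $\Hom(L_\CV,\Z)$ only through the permutation of the symbols $\omega_{uv}$. By Lemma~\ref{lem_paths}, this module is $H_{g-1}(PB_g;\Z)$. The theorem is proved.

The group $\Sp(2g,\Z)$ is also transitive on ordered splittings, so any one Mess class generates the module. Finally, we have seen that
$$
H_{3g-5}(\I;\Z)\otimes\Z/p\to H_{3g-5}(\I;\Z/p)
$$
is onto for every prime $p$. By the universal coefficient theorem, $H_{3g-6}(\I;\Z)$ has no $p$-torsion.
\end{proof}

\end{document}
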